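\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[a4paper,margin=2.3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\hh}{\mathbb H}
\newcommand{\rr}{\mathbb R}
\newcommand{\cc}{\mathbb C}
\newcommand{\ww}{\mathbb W}
\newcommand{\hor}{\mathcal H}
\newcommand{\s}{\mathcal S}
\newcommand{\cat}{\mathcal C}
\newcommand{\G}{\mathcal G}
\newcommand{\Q}{\mathcal Q}
\newcommand{\eps}{\varepsilon}
\newcommand{\II}{\mathrm{II}}
\newcommand{\bc}{\mathfrak b_c}
\newcommand{\gc}{\mathfrak g_c}
\DeclareMathOperator{\trace}{trace}
\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
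\numberwithin{equation}{section}

\title[Bernstein-type theorems in the Heisenberg group]{Sharp Bernstein-type theorems for minimal hypersurfaces in the Heisenberg group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the complete, non-characteristic minimal hypersurfaces of $\hh^n$, $n\geq2$, whose fundamental function is constant along the complex tangent distribution. As a consequence, this single condition forces stable hypersurfaces to be vertical hyperplanes exactly when $n\leq3$, with no bound on the area growth. We also show that the rigidity theorem of Giovannardi, Pinamonti and Verzellesi holds exactly when $n\leq 7$. Finally, with no structural or regularity assumption, we prove that a global perimeter minimizer which is flat enough along a sequence of large scales is a vertical half-space. This rests on an improvement of flatness theorem, which also yields the partial regularity of minimizers.
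\end{abstract}
\maketitle

\section{Introduction}

This paper is concerned with the rigidity of minimal hypersurfaces in the sub-Riemannian Heisenberg groups $\hh^n$, $n\geq2$. Giovannardi, Pinamonti and Verzellesi \cite{GPV} proved that complete, stable, non-characteristic hypersurfaces of $\hh^2$ are vertical hyperplanes, under three structural assumptions and a bound on the area growth. We show that either of the first two assumptions is enough by itself, and we find the exact range of dimensions in which their theorem holds. Both facts come from a classification which does not use stability. We then prove a Bernstein-type theorem for perimeter minimizers which requires neither structure nor smoothness. We begin with some background.

\subsection*{The Euclidean Bernstein problem}
A complete, connected, two-sided, stable minimal hypersurface immersed in $\rr^d$ is a hyperplane when $d\leq7$. We shall use the case $d=4$, due to Chodosh and Li \cite{CL}, the case $d=6$, due to Mazet \cite{Ma}, and the statement for all $d\leq7$, recently completed by Hong, Li and Wang \cite[Corollary 1.2]{HLW}. In $\rr^8$ there is a smooth, connected, properly embedded, area-minimizing hypersurface $M_0$ which is not flat (cf. \cite{BDG,HS}).

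\subsection*{The sub-Riemannian Bernstein problem}
In $\hh^1$, complete, stable, non-characteristic surfaces are vertical planes (cf. \cite{DGNP,HRR}). Counterexamples in $\hh^n$, $n\geq5$, were obtained in \cite{BSV} by lifting Euclidean graphs. Very recently, Giovannardi and Verzellesi \cite{GV} constructed, for every $n\geq 2$, a global perimeter minimizer bounded by a smooth, non-characteristic, entire intrinsic graph which is not a vertical hyperplane. So some additional hypothesis is always needed, and the question becomes how little is enough.

\subsection*{Structural assumptions}
Unless otherwise stated, hypersurfaces are smooth, connected, two-sided, immersed and without boundary. If $S$ is non-characteristic, let $\nu$ be its horizontal unit normal, $\alpha$ its fundamental function, $\tilde h$ its symmetric horizontal second fundamental form and $\hor'TS$ its complex tangent distribution (cf. Section \ref{sec:prel}). The assumptions of \cite{GPV} are
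\begin{gather}
J(\nu)\text{ is an eigenvector of }\tilde h,\tag{P1}\label{P1}\\
X\alpha=0\quad\text{for every }X\in\hor'TS,\tag{P2}\label{P2}\\
J(\nu)\alpha+\alpha^2\geq0,\tag{P3}\label{P3}
\end{gather}
together with the growth condition
\begin{equation}\label{growth}
\sigma_\hor(S\cap B_r(p))=O(r^{2n+1})\qquad\text{as }r\to\infty.
\end{equation}
The main theorem of \cite{GPV} states that a complete, embedded, stable, non-characteristic hypersurface of $\hh^2$ with these four properties is a vertical hyperplane. Its proof follows the method of Schoen, Simon and Yau. The examples of \cite{GV} satisfy \eqref{growth} and violate each of \eqref{P1}, \eqref{P2}, \eqref{P3}.

\subsection*{A classification theorem}
Write points of $\hh^n$ as $(z,t)$, with $z=x+iy\in\cc^n$. A \emph{vertical cylinder} is a hypersurface $M\times\rr$, with $M$ a hypersurface of $\cc^n$. Consider also
\[
\cat_1=\left\{|z|\geq1,\ |t|=\int_1^{|z|}\frac{r\,dr}{\sqrt{r^{4n-2}-1}}\right\},\quad
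\cat_2=\left\{|x|\geq1,\ |t-\langle x,y\rangle|=\int_1^{|x|}\frac{2r\,dr}{\sqrt{r^{2n-2}-1}}\right\}.
\]
The first is the catenoid of Ritor\'e and Rosales \cite{RR}. The second is the radial solution of the reduced equation studied in \cite{GV}.

\begin{theorem}[Classification]\label{thm:class}
Let $n\geq2$, and let $S$ be a complete, non-characteristic, minimal hypersurface in $\hh^n$. Assume \eqref{P2}, or assume that $n=2$ and \eqref{P1} holds. Then either $S$ is a vertical cylinder or, up to a left translation, a unitary rotation and a dilation, $S$ is a covering of $\cat_1$ or of $\cat_2$. In the second case $S$ is unstable.
\end{theorem}

The closest earlier results concern the umbilic hypersurfaces of Cheng, Chiu, Hwang and Yang \cite{CCHY}, which satisfy both \eqref{P1} and \eqref{P2}. The main step of our proof is to show that \eqref{P2} implies \eqref{P1} unless $S$ is vertical.

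\subsection*{An application to the stable Bernstein problem}

\begin{theorem}\label{thm:stable}
Let $S$ be a complete, non-characteristic, stable hypersurface in $\hh^n$. Then $S$ is a vertical hyperplane in each of the following cases:
\begin{enumerate}
\item $n=2$, and $S$ satisfies \eqref{P1} or \eqref{P2};
\item $n=3$, and $S$ satisfies \eqref{P2};
\item $4\leq n\leq7$, $S$ satisfies \eqref{P1} and \eqref{P2}, and $\sigma_\hor(S\cap B_r(p))$ grows at most polynomially.
\end{enumerate}
The dimensional bounds are optimal. For every $n\geq4$ there is a complete, embedded, stable, non-characteristic hypersurface which satisfies \eqref{P2}, \eqref{P3} and \eqref{growth} and is not a hyperplane. For every $n\geq8$ there is one which satisfies \eqref{P1} as well.
\end{theorem}

Thus, in the theorem of \cite{GPV}, one can drop \eqref{P3}, \eqref{growth}, embeddedness, and either one of \eqref{P1}, \eqref{P2}. By \cite{GV}, one cannot also drop the other. We do not know whether \eqref{P3} alone suffices when $n=2,3$, whether \eqref{P1} alone suffices when $3\leq n\leq7$, or whether the growth bound in (3) is needed.

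\subsection*{Rigidity without structural assumptions}
For perimeter minimizers, the structural assumptions can be replaced by a condition at infinity which is also necessary. Let $\nu\in\cc^n$ be a unit vector. We say that a set $E$ is \emph{$\eps$-flat in $B_r(p)$ in the direction $\nu$} if, inside $B_r(p)$ and up to null sets,
\[
\{\langle z-z(p),\nu\rangle<-\eps r\}\subseteq E\subseteq\{\langle z-z(p),\nu\rangle<\eps r\}.
\]

\begin{theorem}\label{thm:flat}
For every $n\geq2$ there is $\eps_1>0$ with the following property. Let $E\subseteq\hh^n$ be a global perimeter minimizer which is $\eps_1$-flat in $B_{R_j}(0)$, in some direction $\nu_j$, for a sequence $R_j\to\infty$. Then $E$ is a vertical half-space. In particular, this holds if one blow-down of $E$ is a vertical half-space.
\end{theorem}

For instance, a perimeter minimizing entire intrinsic graph with sublinear growth, or with small intrinsic Lipschitz constant, is a vertical hyperplane. Theorem \ref{thm:flat} fails in $\hh^1$ (cf. Remark \ref{rem:H1}). It follows from a local result.

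\begin{theorem}[Improvement of flatness]\label{thm:impr}
For every $n\geq2$ there are $\eps_0,\varrho\in(0,1)$ and $C_0>0$ with the following property. Let $E$ be a perimeter minimizer in $B_1(0)$ with $0\in\partial E$. If $E$ is $\eps$-flat in $B_1(0)$ in the direction $\nu$, with $0<\eps\leq\eps_0$, then $E$ is $\frac\eps2$-flat in $B_\varrho(0)$ in a direction $\tilde\nu$ with $|\tilde\nu-\nu|\leq C_0\eps$.
\end{theorem}

\begin{corollary}\label{cor:reg}
Let $n\geq2$, and let $E$ be a perimeter minimizer in an open subset of $\hh^n$. Near every point of the reduced boundary, $\partial E$ is an $\hh$-regular hypersurface in the sense of \cite{FSSC}, with H\"older continuous horizontal normal.
\end{corollary}

The first steps of De Giorgi's regularity scheme in $\hh^n$ were carried out by Monti, Stefani and Vittone: Lipschitz approximation \cite{Mo1,MS}, a height estimate \cite{MV2}, and harmonic approximation under a stronger notion of minimality \cite{Mo2} (cf. also \cite{Yu}). To our knowledge, the decay step was missing. We follow the viscosity approach of Savin \cite{Sa}, but replace his Harnack inequality with a De Giorgi-type height bound. The use of the Sobolev inequality on vertical slices in that bound is borrowed from \cite{MV2}.

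\subsection*{Plan of the paper}
Section \ref{sec:prel} fixes the notation. In Section \ref{sec:structure} we write the Codazzi equations in a unitary frame. Theorem \ref{thm:class} is proved in Section \ref{sec:class}, and Theorem \ref{thm:stable} in Section \ref{sec:stable}. The last two sections are independent of Sections \ref{sec:structure}--\ref{sec:stable}. In Section \ref{sec:impr} we prove Theorem \ref{thm:impr}, and in Section \ref{sec:bern} we deduce Theorem \ref{thm:flat} and Corollary \ref{cor:reg}.

\section{Preliminaries}\label{sec:prel}

\subsection{The Heisenberg group}
We use the conventions of \cite{GPV}. Let $\langle u,v\rangle=\Real(u^*v)$ be the Euclidean product of complex vectors, where $u^*=\bar u^T$. The group law of $\hh^n=\cc^n\times\rr$ is $(z,t)\cdot(\tilde z,\tilde t)=(z+\tilde z,t+\tilde t-\langle iz,\tilde z\rangle)$. The fields
\[
X_j=\partial_{x_j}+y_j\partial_t,\qquad Y_j=\partial_{y_j}-x_j\partial_t,\qquad T=\partial_t
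\]
are left-invariant, and we declare them orthonormal. The horizontal distribution $\hor$ is the kernel of $\theta=dt+\langle iz,dz\rangle$. We identify $\hor_p$ with $\cc^n$ through $dz$. Then the complex structure $J$ is multiplication by $i$, and the pseudohermitian connection is ordinary differentiation of $\cc^n$-valued maps. We write $\nabla^\hor$ for the horizontal gradient and $B_r(p)$ for Carnot--Carath\'eodory balls. All the hypotheses of our theorems are invariant under left translations, unitary rotations of $z$, and the dilations $(z,t)\mapsto(rz,r^2t)$.

\subsection{Perimeter minimizers}
A set $E$ has locally finite perimeter if $\nabla^\hor 1_E=-\nu_E|\partial E|$ for a Radon measure $|\partial E|$ and a unit horizontal field $\nu_E$. We denote by $\partial E$ the support of $|\partial E|$. The set $E$ is a \emph{perimeter minimizer} in an open set $\Omega$ if $|\partial E|(U)\leq|\partial F|(U)$ whenever $E\triangle F\Subset U\Subset\Omega$. It is a \emph{global} minimizer if $\Omega=\hh^n$. Minimizers satisfy the density estimates
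\begin{equation}\label{density}
\min\{|E\cap B_r(p)|,|B_r(p)\setminus E|\}\geq c(n)r^{2n+2}
\end{equation}
for $p\in\partial E$ and $B_r(p)\Subset\Omega$ (cf. \cite[Theorem 4.1]{MV2}). Inclusions between measurable sets are understood up to null sets.

\subsection{Non-characteristic hypersurfaces}
A hypersurface $S$ is \emph{non-characteristic} if $T_pS\neq\hor_p$ at every point, and \emph{complete} if its induced Riemannian metric is complete. Let $\nu$ be a unit horizontal field orthogonal to $\hor TS=\hor\cap TS$, and put $e=J(\nu)$. Let $\hor'TS$ be the orthogonal complement of $e$ in $\hor TS$. The \emph{fundamental function} $\alpha$ is defined by requiring that $\s=T-\alpha\nu$ be tangent to $S$. Throughout,
\[
m=n-1,\qquad N=2n-1,\qquad \beta=e\alpha,\qquad P=\beta+\alpha^2.
\]
Let $\tilde h$ be the symmetric part of $\langle d\nu(\cdot),\cdot\rangle$ on $\hor TS$, and let $\ell=\tilde h(e,e)$. By \cite[Section 3]{GPV}, for $X,Y\in\hor TS$,
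\begin{equation}\label{dnu}
\langle d\nu(X),Y\rangle=\tilde h(X,Y)-\alpha\langle iX,Y\rangle,\qquad \langle d\nu(\s),Y\rangle=Y\alpha+2\alpha^2\langle e,Y\rangle.
\end{equation}
The surface measure $\sigma_\hor$ is the Riemannian one divided by $\sqrt{1+\alpha^2}$, and areas are counted with multiplicity. The hypersurface is \emph{minimal} if $\trace\tilde h=0$. It is \emph{stable} if it is minimal and, for every $f\in C^1_c(S)$,
\begin{equation}\label{stability}
\int_S\left(|\nabla^{\hor,S}f|^2-qf^2\right)d\sigma_\hor\geq0,\qquad q=|\tilde h|^2+4P+(N-1)\alpha^2.
\end{equation}
Here $\nabla^{\hor,S}$ is the gradient along $\hor TS$.

\begin{example}[Vertical cylinders]\label{ex:vertical}
If $S$ is complete and $\alpha\equiv0$, the flow of $T$ gives $S=M\times\rr$, with $M$ complete in $\cc^n$. Conditions \eqref{P2} and \eqref{P3} hold, $\tilde h$ is the second fundamental form of $M$, and $\sigma_\hor$ is the product measure.

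Moreover, $S$ is stable if and only if $M$ is. Indeed, $\nabla^{\hor,S}f=\nabla^Mf-(iz)^\top\partial_tf$, where $\top$ denotes projection onto $TM$. Testing \eqref{stability} with $g(z)\chi(t/R)$ and letting $R\to\infty$ gives one implication. For the other, $g=(\int f^2dt)^{1/2}$ satisfies $g\nabla^Mg=\int f\nabla^{\hor,S}f\,dt$, whence $|\nabla^Mg|^2\leq\int|\nabla^{\hor,S}f|^2dt$.

Finally, $B_r(0)$ lies between two sets of the form $\{|z|<cr,\ |t|<cr^2\}$. So the area growth of $S$ is that of $M$ multiplied by $r^2$.
\end{example}

\begin{example}[The two catenoids]\label{ex:cat}
For the graph $t=g(r)$, $r=|z|$, the horizontal normal is $-(g'+ir)z/(rW)$, where $W=\sqrt{g'^2+r^2}=1/\alpha$. The graph is minimal if $r^{2n-1}g'/W$ is constant. For the graph $t=\langle x,y\rangle+g(r)$, $r=|x|$, the normal is $-(g'+2ir)x/(rW)$, where $W=\sqrt{g'^2+4r^2}=1/\alpha$. This graph is minimal if $r^{n-1}g'/W$ is constant. In both cases $\nabla^\hor r\in\cc\nu$, so \eqref{P2} holds.

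Hence $\cat_1$ and $\cat_2$ are complete, non-characteristic minimal hypersurfaces satisfying \eqref{P2}. The function $\alpha$ vanishes exactly on their \emph{waists}
\[
\Sigma_1=\{|z|=1,\ t=0\},\qquad\Sigma_2=\{|x|=1,\ t=\langle x,y\rangle\}.
\]
The isometries of $\hh^n$ preserving $\cat_j$ act transitively on $\Sigma_j$.
\end{example}

\section{Structure equations}\label{sec:structure}

\subsection{Unitary frames}
Let $S$ be non-characteristic and minimal. Complete $\nu$ to a local unitary frame $\nu,f_1,\dots,f_m$ of $\cc^n$, which identifies $\hor'TS$ with $\cc^m$. Define real one-forms $\eta,\rho$ and $\cc^m$-valued one-forms $\zeta,\pi$ on $S$ by
\[
dz=(i\eta-\alpha\theta)\nu+\sum_a\zeta^af_a,\qquad d\nu=i\rho\,\nu+\sum_a\pi^af_a.
\]
The coframe $(\zeta,\eta,\theta)$ is dual to the splitting $TS=\hor'TS\oplus\rr e\oplus\rr\s$.

Let $D$ be the connection on $\hor'TS$ obtained by projecting $d$. For a function or tensor $F$, we write $F'$ and $\dot F$ for its covariant derivatives along $e$ and $\s$. The gradient of a real function $f$ along $\hor'TS$ is denoted by $\nabla'f\in\cc^m$. By \eqref{dnu},
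\begin{equation}\label{rhopi}
\rho=\ell\eta+\langle\xi,\zeta\rangle+(P+\alpha^2)\theta,\qquad \pi=\Lambda\zeta+b\bar\zeta+\xi\eta+(\nabla'\alpha)\theta,\qquad\Lambda=K-i\alpha I,
\end{equation}
where $\xi\in\cc^m$, the matrix $K$ is Hermitian and the matrix $b$ is symmetric. Condition \eqref{P1} reads $\xi=0$, and \eqref{P2} reads $\nabla'\alpha=0$. Moreover,
\begin{equation}\label{traces}
\ell+2\trace K=0,\qquad|\tilde h|^2=\ell^2+2|\xi|^2+2|K|^2+2|b|^2.
\end{equation}
Differentiating $\theta$, $dz$ and $d\nu$, we obtain
\begin{gather}
d\theta=2\alpha\,\eta\wedge\theta+i\zeta^T\wedge\bar\zeta,\qquad d\eta=-\alpha\theta\wedge\rho-\Imag(\zeta^T\wedge\bar\pi),\qquad D\zeta=(i\eta-\alpha\theta)\wedge\pi,\label{first}\\
D\pi=i\rho\wedge\pi,\qquad d\rho=i\pi^T\wedge\bar\pi.\label{second}
\end{gather}
The measure $\sigma_\hor$ is a constant multiple of $\eta\wedge\theta\wedge(d\theta)^m$. The contraction of this form with $e$ is $\theta\wedge(d\theta)^m$, so the Lie derivative of $\sigma_\hor$ along $e$ is
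\begin{equation}\label{dive}
\mathcal L_e\sigma_\hor=2n\alpha\,\sigma_\hor.
\end{equation}

\subsection{Codazzi equations}

\begin{proposition}
Let $f\in C^\infty(S)$ and $g=\nabla'f$. Then
\begin{align}
D\xi|_{\hor'TS}&=\big(\Lambda'+i(\Lambda-\ell)\Lambda-ib\bar b\big)\zeta+\big(b'+i(\Lambda-\ell)b-ib\bar\Lambda+i\xi\xi^T\big)\bar\zeta,\label{Ca}\\
\xi'&=\nabla'\ell-i\ell\xi+3i\Lambda^*\xi-3ib\bar\xi,\label{Cb}\\
\nabla'(f')&=g'-i\Lambda^*g+ib\bar g+if'\xi.\label{Cc}
\end{align}
If \eqref{P2} holds, then also
\begin{align}
\dot\Lambda&=\alpha\big(\Lambda^2+b\bar b+\tfrac12\xi\xi^*\big)+i(P+\alpha^2)\Lambda,\label{Cd}\\
\dot\xi&=\big(\alpha\Lambda+\alpha\ell+i(P+\alpha^2)\big)\xi+\alpha b\bar\xi,\label{Ce}\\
\nabla'(\dot f)&=\dot g-\alpha(\Lambda^*g+b\bar g+f'\xi),\label{Cf}\\
P'&=-\alpha\big(|\tilde h|^2+(N+3)P\big).\label{Cg}
\end{align}
\end{proposition}

\begin{proof}
On $\hor'TS$, equations \eqref{first} give $\iota_ed\theta=0$, $\iota_ed\eta=\langle i\xi,\zeta\rangle$ and $\iota_eD\zeta=i\pi$. Insert \eqref{rhopi} in \eqref{second}, and contract \eqref{second} and $d(df)=0$ with $e$. On $\hor'TS$ we get
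\begin{gather*}
\Lambda'\zeta+b'\bar\zeta+i\Lambda\pi-ib\bar\pi-D\xi+\langle i\xi,\zeta\rangle\xi=i\ell\pi-i\langle\xi,\zeta\rangle\xi,\\
-d\ell+\ell\langle i\xi,\zeta\rangle+\langle\xi',\zeta\rangle+\langle\xi,i\pi\rangle=-2\langle\xi,i\pi\rangle,\\
\langle g',\zeta\rangle+\langle g,i\pi\rangle+f'\langle i\xi,\zeta\rangle-d(f')=0.
\end{gather*}
Since $\langle u,\pi\rangle=\langle\Lambda^*u+b\bar u,\zeta\rangle$ on $\hor'TS$, these are \eqref{Ca}, \eqref{Cb} and \eqref{Cc}.

Assume \eqref{P2}. On $\hor TS$ we have $\iota_\s d\theta=-2\alpha\eta$, $\iota_\s d\eta=-\alpha\rho$ and $\iota_\s D\zeta=-\alpha\pi$. Contracting $d(df)=0$ with $\s$ gives \eqref{Cf}. Contracting the first equation in \eqref{second} with $\s$ gives
\[
\dot\Lambda\zeta+\dot b\bar\zeta+\dot\xi\eta-\alpha(\Lambda\pi+b\bar\pi+\xi\rho)=i(P+\alpha^2)\pi\qquad\text{on }\hor TS.
\]
Its $\zeta$- and $\eta$-components are \eqref{Cd} and \eqref{Ce}. The second equation in \eqref{second}, evaluated on $(e,\s)$, reads
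\[
(P+\alpha^2)'=\dot\ell-\alpha(\ell^2+|\xi|^2+2P+2\alpha^2).
\]
By \eqref{traces} and the trace of \eqref{Cd}, $\dot\ell=-\alpha(2|K|^2+2|b|^2+|\xi|^2+2mP)$. This proves \eqref{Cg}.
\end{proof}

\section{The classification theorem}\label{sec:class}

In this section $S$ is complete, non-characteristic and minimal. The integral curves of the unit field $e$, called \emph{characteristic curves}, are therefore defined on $\rr$. Along such a curve we put
\[
v(s)=\exp\int_0^s\alpha,\qquad\text{so that}\qquad v'=\alpha v,\quad v''=Pv.
\]

\begin{proposition}\label{prop:P1P2}
If $n=2$, then \eqref{P1} implies \eqref{P2}.
\end{proposition}

\begin{proof}
Here $K=k$ is a real number, $\ell=-2k$ and $\xi=0$. The $\zeta$-component of \eqref{Ca} gives $k'=-4\alpha k$ and $P=3k^2-|b|^2$. By \eqref{Cb} we have $\nabla'k=0$, and then \eqref{Cc} gives $\nabla'(k')=0$. Hence $k\nabla'\alpha=0$.

If $k$ vanishes at a point, it vanishes along the characteristic curve through that point. There $P\leq0$, so $v$ is positive and concave on $\rr$, hence constant, and $\alpha=0$. Therefore $\nabla'\alpha=0$ on $\{\alpha\neq0\}$, and so everywhere.
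\end{proof}

From now on we assume \eqref{P2}.

\subsection{The fundamental function along characteristic curves}
Equation \eqref{Cg} can be written as
\begin{equation}\label{jacobi}
\alpha''=\beta'=-\alpha\G,\qquad\G=|\tilde h|^2+(N+5)\beta+(N+3)\alpha^2.
\end{equation}

\begin{lemma}\label{lem:zero}
Suppose that $\alpha\not\equiv0$ on a characteristic curve. Then the zeros of $\alpha$ and of $\beta$ on this curve are isolated, and the curve contains a point where $\alpha=0$ and $\beta>0$.
\end{lemma}

\begin{proof}
By uniqueness for the linear equation \eqref{jacobi}, $\alpha$ and $\beta$ have no common zero. At a zero of $\beta$ we have $\G>0$, so $\beta'\neq0$. This proves the first claim.

Replacing $\nu$ with $-\nu$ changes the signs of $\alpha$ and $e$ and preserves $\beta$. So we may assume that $\alpha(0)>0$. It suffices to find a zero of $\alpha$ in $(-\infty,0)$, since $\beta>0$ at the largest one. Suppose instead that $\alpha>0$ on $(-\infty,0]$, so that $v'>0$ there. If $P\leq0$ on this half-line, then $v$ is concave with $v'(0)>0$, and cannot stay positive. Hence $P(s_0)>0$ for some $s_0\leq0$. By \eqref{Cg}, $Pv^{N+3}$ is non-increasing on $(-\infty,0]$. Since $v\leq v(s_0)$ on $(-\infty,s_0]$, the function $v''=Pv$ has a positive lower bound there. This contradicts $v'>0$.
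\end{proof}

\subsection{The zero set of the fundamental function}
Let $U=\{\beta\neq0\}$. Restricting $d(\beta\eta+\dot\alpha\theta)=0$ to $\hor'TS$ gives $\beta K+\dot\alpha I=0$. So on $U$ we have, for a real function $k$,
\[
K=kI,\qquad\Lambda=\lambda I,\qquad\lambda=k-i\alpha,\qquad\ell=(1-N)k,\qquad\dot\alpha=-k\beta.
\]
Applying \eqref{Cc} and \eqref{Cf} to $f=\alpha$, and then using \eqref{Cb}, we find
\begin{equation}\label{U1}
\nabla'\beta=i\beta\xi,\qquad\nabla'k=-i\bar\lambda\xi,\qquad\xi'=i\big((N+2)\bar\lambda+(N-1)k\big)\xi-3ib\bar\xi.
\end{equation}
The set $\{\alpha\neq0\}$ is dense in $U$. Hence \eqref{Cd} and \eqref{traces} show that, for a smooth function $\mu\geq0$ on $U$,
\begin{equation}\label{U2}
b\bar b+\tfrac12\xi\xi^*=\mu I,\qquad\dot k=\alpha(k^2+P+\mu),\qquad|\tilde h|^2=N(N-1)k^2+(N-1)\mu+|\xi|^2.
\end{equation}
The next proposition is the key step.

\begin{proposition}\label{prop:key}
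At a point where $\alpha=0$, $\beta\neq0$ and $\xi\neq0$, we have
\begin{equation}\label{key}
3(N+5)\beta+(3N-1)\mu+8|\xi|^2+N(7N-6)k^2=0.
\end{equation}
In particular, $\xi=0$ wherever $\alpha=0$ and $\beta>0$.
\end{proposition}

\begin{proof}
Near the given point, $\Sigma=\{\alpha=0\}$ is a hypersurface of $S$ tangent to $\hor'TS$, and $\xi\neq0$. Identities valid on $\Sigma$ may therefore be differentiated with $\nabla'$.

\emph{Step 1.} Apply \eqref{Cc} to $f=\beta$. By \eqref{U1},
\[
\nabla'(\beta')=2i\beta'\xi+\beta\big(4b\bar\xi-2Nk\xi-i(N+1)\alpha\xi\big).
\]
Since $\beta'=-\alpha\G$, we obtain on $U$
\begin{equation}\label{S0}
\alpha(\nabla'\G-2i\G\xi)+\beta\big(4b\bar\xi-2Nk\xi-i(N+1)\alpha\xi\big)=0.
\end{equation}
On $\Sigma$, this and \eqref{U1} give
\begin{equation}\label{S1}
b\bar\xi=\tfrac N2k\xi,\qquad\xi'=\tfrac i2(N+2)k\xi.
\end{equation}
Differentiate \eqref{S0} along $e$, use \eqref{S1} and divide by $\beta$. On $\Sigma$ we get
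\begin{equation}\label{S2}
\nabla'\G-2i\G\xi+4b'\bar\xi-\big(2Nk'+2iN(N+2)k^2+i(N+1)\beta\big)\xi=0.
\end{equation}
It remains to compute $\nabla'\G$ and $b'\bar\xi$.

\emph{Step 2.} Let $g=\nabla'k=-i\bar\lambda\xi$. By \eqref{Ce}, $\dot\xi=((2-N)\alpha k+iP)\xi+\alpha b\bar\xi$. Together with \eqref{U2} and $\dot\alpha=-k\beta$, this gives
\[
\dot g=-i\alpha\Big(\big(k^2+\mu+ik\alpha+(2-N)k\bar\lambda\big)\xi+\bar\lambda b\bar\xi\Big).
\]
Thus every term of \eqref{Cf}, with $f=k$, contains the factor $\alpha$. Divide by $\alpha$ and restrict to $\Sigma$ by continuity:
\[
\nabla'\mu+i(\beta-2k^2)\xi=-i\big((2-N)k^2+\mu\big)\xi-2ikb\bar\xi-k'\xi.
\]
By \eqref{S1}, this simplifies to
\begin{equation}\label{S3}
\nabla'\mu=-(k'+i\beta+i\mu)\xi\qquad\text{on }\Sigma.
\end{equation}

\emph{Step 3.} By \eqref{S1}, $b\bar b\xi=\frac{N^2}4k^2\xi$ on $\Sigma$. Applying the first identity in \eqref{U2} to $\xi\neq0$, we find that on $\Sigma$
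\begin{equation}\label{S4}
|\xi|^2=2\mu-\tfrac{N^2}2k^2,\qquad\text{whence}\qquad\nabla'|\xi|^2=2\nabla'\mu+iN^2k^2\xi.
\end{equation}
On the other hand, on $\Sigma$ equation \eqref{Ca} reads
\[
D\xi|_{\hor'TS}=\big(k'+i(Nk^2-\beta)-ib\bar b\big)\zeta+\big(b'+i(N-1)kb+i\xi\xi^T\big)\bar\zeta.
\]
Taking the scalar product with $\xi$, we obtain
\[
\tfrac12\nabla'|\xi|^2=b'\bar\xi+\Big(k'+i\beta-iNk^2+i\tfrac{N^2}4k^2+i\tfrac{N(N-1)}2k^2+i|\xi|^2\Big)\xi.
\]
Comparison with \eqref{S3} and \eqref{S4} gives
\begin{equation}\label{S5}
b'\bar\xi=-\Big(2k'+i\big(2\beta+\tfrac32|\xi|^2+\tfrac{N(N-3)}2k^2\big)\Big)\xi.
\end{equation}

\emph{Step 4.} By \eqref{jacobi}, \eqref{U1}, \eqref{U2}, \eqref{S3} and \eqref{S4}, on $\Sigma$ we have
\begin{align*}
\G&=N(N-1)k^2+(N-1)\mu+|\xi|^2+(N+5)\beta,\\
\nabla'\G&=-\Big((N+1)k'+i\big((N+1)\mu-4\beta+N(N-2)k^2\big)\Big)\xi.
\end{align*}
Insert these and \eqref{S5} in \eqref{S2}. The left-hand side becomes a complex multiple of $\xi$, and the vanishing of the imaginary part of its coefficient is \eqref{key}.
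\end{proof}

\subsection{Proof of Theorem \ref{thm:class}}
By Proposition \ref{prop:P1P2} and Example \ref{ex:vertical}, we may assume that \eqref{P2} holds and that $\alpha\not\equiv0$. By Lemma \ref{lem:zero}, the set $\{\alpha=0,\ \beta>0\}$ is not empty. Let $\Sigma$ be one of its connected components. Since $e$ is transversal to $\Sigma$, its flow defines a local diffeomorphism $\Phi:\Sigma\times\rr\to S$. Let $\Omega$ be the image of $\Phi$.

\emph{Step 1: the equations along characteristic curves.} By Lemma \ref{lem:zero}, $U\cap\Omega$ is dense in $\Omega$. So $k$ and $\mu$ extend smoothly to $\Omega$, and \eqref{U1}, \eqref{U2} hold there. By Proposition \ref{prop:key}, $\xi=0$ on $\Sigma$. The last equation in \eqref{U1} is linear and homogeneous in $\xi$, so $\xi=0$ on $\Omega$. Now \eqref{Ca} gives $\lambda'+i(\lambda-\ell)\lambda=i\mu$ and $b'=(i\ell-2\alpha)b$. Hence
\begin{equation}\label{ode}
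\alpha'+\alpha^2=P=Nk^2-\mu,\qquad k'=-2n\alpha k,\qquad\mu'=-4\alpha\mu.
\end{equation}

\emph{Step 2: the waist.} On $\Sigma$ we have $\eta=k\theta$, and $\theta$ is a contact form with kernel $\hor'TS$. Since $\nabla'k=\nabla'\beta=0$, the functions $k$, $\beta$ and $\mu=Nk^2-\beta$ are constant on $\Sigma$. As $\beta$ is a positive constant, $\Sigma$ is closed in $S$, hence complete, and $k\neq0$. Reversing $\nu$ if necessary, we assume $k>0$. On $\Sigma$,
\[
dz=ik\theta\,\nu+\zeta,\qquad d\nu=i(k^2-\mu)\theta\,\nu+k\zeta+b\bar\zeta.
\]
So $z:\Sigma\to\cc^n$ is an immersed hypersurface with unit normal $\nu$. The real symmetric map $X\mapsto b\bar X$ anticommutes with $i$ and has square $\mu I$. Therefore the principal curvatures are the constants $(k^2-\mu)/k$ and $k\pm\sqrt\mu$.

By Segre's theorem \cite{Se}, a connected Euclidean hypersurface with constant principal curvatures lies in a hyperplane, a round sphere or a spherical cylinder. In particular it has at most one non-zero principal curvature. So $\mu=0$ or $\mu=k^2$.
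\begin{itemize}
\item If $\mu=0$, a left translation and a dilation give $|z|=1$, $\nu=z$ and $k=1$.
\item If $\mu=k^2$, let $V\subseteq\hor'TS$ be the eigenspace of the curvature $2k$. The axis of the cylinder is parallel to $i(V\oplus\rr\nu)$, which is Lagrangian. A left translation, a rotation and a dilation give $|x|=1$, $\nu=x$ and $k=\frac12$.
\end{itemize}
On $\Sigma$ we have $dt=\theta-\langle iz,dz\rangle=\langle i(\nu/k-z),dz\rangle$. This equals $0$ in the first case and $d\langle x,y\rangle$ in the second. After a vertical translation, the immersion $\iota:S\to\hh^n$ thus maps $\Sigma$ into $\Sigma_j$, with $j=1$ or $j=2$. Since $\Sigma$ is complete, $\iota|_\Sigma$ is a covering of $\Sigma_j$.

\emph{Step 3: identification of $S$.} By Example \ref{ex:cat}, the above discussion applies to $\cat_j$. By Lemma \ref{lem:zero} and symmetry, $\beta>0$ on $\Sigma_j$. Hence every characteristic curve of $\cat_j$ meets $\Sigma_j$ exactly once, and the flow of $e$ is a diffeomorphism $\Psi:\Sigma_j\times\rr\to\cat_j$.

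On both hypersurfaces, $(\alpha,k,\mu)$ solves \eqref{ode} with the same initial values. So $\ell$ is the same function of the flow parameter $s$. The characteristic curves are the horizontal curves which solve $z'=i\nu$, $\nu'=i\ell(s)\nu$. It follows that $\iota\circ\Phi=\Psi\circ(\iota|_\Sigma\times\mathrm{id})$, which is a covering of $\cat_j$. In particular, the metric pulled back to $\Sigma\times\rr$ is complete. Hence $\Phi$ is onto, and $\iota:S\to\cat_j$ is a covering.

\emph{Step 4: instability.} The parameter $s$ on $\cat_j$ lifts to $S$, and $\alpha,k,\mu,v$ depend on $s$ only. Since $\alpha$ has the sign of $s$, we have $v\geq1$. Also $\nabla's=0$, because $\nabla'\alpha=0$ and $\beta$ has isolated zeros in $s$. By \eqref{dive}, $d\sigma_\hor$ is a constant multiple of $v^{2n}\,ds$ times the Euclidean area element of the waist. By \eqref{stability}, \eqref{U2} and \eqref{ode},
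\[
q\geq(N-1)(Nk^2+\mu)+4P\geq(N+3)P.
\]
Let $\chi\in C^1_c(\rr)$ and $\psi=\chi v^{-N}$. Integration by parts gives
\[
\int_\rr v^{1-N}P\chi^2\,ds=\int_\rr v^{1-N}(N\alpha^2\chi^2-2\alpha\chi\chi')\,ds.
\]
Therefore
\begin{align*}
I(\psi):=\int_\rr(\psi'^2-q\psi^2)v^{2n}ds&\leq\int_\rr v^{1-N}\big(\chi'^2+6\alpha\chi\chi'-3N\alpha^2\chi^2\big)ds\\
&\leq\int_\rr v^{1-N}\big(4\chi'^2-3(N-1)\alpha^2\chi^2\big)ds.
\end{align*}
Since $v\geq1$, this is negative if $\chi=1$ on $[-L,L]$, $\chi=0$ outside $[-2L,2L]$, $|\chi'|\leq2/L$ and $L$ is large. Fix such a $\psi$.

If $j=1$, then $S=\cat_1$ and the waist is compact, so $f=\psi(s)$ violates \eqref{stability}. If $j=2$, take $f=\psi(s)\chi_0(y/R)$ with $\chi_0$ a fixed cut-off function. When $n=2$ and the covering is infinite, multiply $f$ also by a cut-off function of $\vartheta/R$, where $\vartheta$ is the polar angle of $x$. These factors have horizontal gradient $O(1/R)$. Along characteristic curves $x/|x|$ is constant and $|y'|\leq1$. So the integral in \eqref{stability} equals a positive multiple of a power of $R$ times $I(\psi)+o(1)$, and is negative for large $R$. \qed

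\section{The stable Bernstein problem}\label{sec:stable}

In order to reach $n=7$, we need a Euclidean splitting result. Its proof uses the Gauss parametrization of Dajczer and Gromoll \cite{DG}.

\begin{proposition}\label{prop:split}
Let $M$ be a complete minimal hypersurface of $\cc^n$ with unit normal $\nu$ and bounded shape operator $A=d\nu$. If $A(i\nu)=0$, then $\nu$ takes values in a Lagrangian subspace of $\cc^n$.
\end{proposition}

\begin{proof}
We may assume $A\not\equiv0$. Let $U$ be a small connected open set on which $A$ has maximal rank. Then $\Gamma=\nu(U)$ is a submanifold of the unit sphere, with tangent space $V=\operatorname{Im}A$ and normal space $L=\ker A$. For $w\in L$, let $\II_w:V\to V$ be the shape operator of $\Gamma$. After shrinking $U$, the spaces $L_0=\{w\in L:\II_w=0\}$ form a bundle over $\Gamma$.

On the set where $A$ has maximal rank, the leaves of $\ker A$ are complete affine subspaces along which $\nu$ is constant (cf. \cite{Fe}). Let $\gamma\mapsto z(\gamma)\in U$ be a local section of the Gauss map, and let $w(\gamma)$ be any normal field of $\Gamma$. Then $z(\gamma)+w(\gamma)$ is a point of $M$ with normal $\gamma$. Differentiating along $V$, and putting $R=(A_z|_V)^{-1}$, we obtain $A_{z+w}(R-\II_w)=I$ on $V$. Hence
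\begin{equation}\label{gauss}
(R-\II_w)^{-1}\ \text{exists, is trace-free, and is bounded uniformly in }w\in L.
\end{equation}

Let now $w$ be a section of $L_0$, and put $\phi(X)=\partial_Xw$ for $X\in V$. Since $\II_w=0$, we have $\phi(X)\in L$, and the Codazzi equation of $\Gamma$ gives $\II_{\phi(X)}Y=\II_{\phi(Y)}X$. So, at a fixed point of $\Gamma$, the cubic polynomial
\[
f(X)=\tfrac12\langle RX,X\rangle-\tfrac16\langle\II_{\phi(X)}X,X\rangle
\]
has Hessian $R-\II_{\phi(X)}$. By \eqref{gauss} and Hadamard's global inversion theorem, $\nabla f$ is a diffeomorphism of $V$. The differential of its inverse is symmetric, trace-free and bounded. So the inverse is the gradient of an entire harmonic function with bounded Hessian, and is affine. Therefore $\II_{\phi(X)}=0$, that is, $\partial_Xw\in L_0$. We conclude that $L_0$ is a fixed subspace of $\cc^n$.

By assumption, the form $\langle i\nu,d\nu\rangle$ vanishes. Its differential gives $iV\perp V$, so that $\II_{i\nu}=0$ and $i\nu\in L_0$. As $L_0$ is orthogonal to $\Gamma$, we get $\langle i\nu(p),\nu(\tilde p)\rangle=0$ for all $p,\tilde p\in U$. By analyticity this holds on $M\times M$. Thus $\nu(M)$ spans an isotropic subspace.
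\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stable}]
In all three cases, Theorem \ref{thm:class} and Example \ref{ex:vertical} give $S=M\times\rr$, with $M$ complete and stable in $\rr^{2n}$. If $n=2$ or $n=3$, then $M$ is a hyperplane by \cite{CL} or \cite{Ma}, respectively.

In case (3) we have $\alpha=0$ and $\xi=0$, so $A(i\nu)=\ell\,i\nu$. Equation \eqref{Cb} gives $\nabla'\ell=0$. The Hermitian part of the $\zeta$-component of \eqref{Ca} gives $K'=0$, whence $\ell'=0$. So $\ell$ is constant. Let $a(r)$ be the area of the intrinsic ball of $M$ with radius $r$ and a fixed centre. It grows at most polynomially, and stability gives $\ell^2a(r)\leq r^{-2}a(2r)$. If $\ell\neq0$, iteration yields $a(r)\to0$ as $r\to\infty$, which is absurd. Hence $A(i\nu)=0$.

Suppose that $M$ is not flat. If $A$ is unbounded, we replace $M$ with the blow-up limit given by the standard point-picking argument. This limit is complete, two-sided, stable and non-flat, has bounded curvature, and still satisfies $A(i\nu)=0$. So in any case Proposition \ref{prop:split} applies, and $M=M'\times\rr^n$ with $M'$ complete and stable in $\rr^n$. Since $n\leq7$, $M'$ is flat by \cite{HLW}, a contradiction.

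For the counterexamples, we lift the hypersurface $M_0\subseteq\rr^8$ of the introduction, in the spirit of \cite{BSV}. If $n\geq4$, take $M=M_0\times\rr^{2n-8}$. It is area-minimizing, so by Example \ref{ex:vertical} the cylinder $M\times\rr$ is stable and satisfies \eqref{P2}, \eqref{P3} and \eqref{growth}. If $n\geq8$, place the factor $\rr^8$ inside the real subspace $\{y=0\}$. Then $i\nu$ is tangent to the flat factor, so \eqref{P1} holds as well.
\end{proof}

\section{Improvement of flatness}\label{sec:impr}

In this section $C$ denotes constants depending only on $n\geq2$, and $\|\cdot\|$ is the total mass of a measure.

\subsection{Vertical slices}
We use the coordinates
\[
s=x_1,\qquad w=(y_1,z_2,\dots,z_n,\tau),\qquad\tau=t-x_1y_1.
\]
They preserve Lebesgue measure, and in them
\[
X_1=\partial_s,\qquad\nabla^\perp:=(Y_1,X_2,Y_2,\dots,X_n,Y_n)=(\partial_{y_1}-2s\partial_\tau,X_2,Y_2,\dots,X_n,Y_n).
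\]
The variable $w$ ranges in the Carnot group $\ww=\{x_1=0\}\cong\rr\times\hh^{n-1}$, of homogeneous dimension $Q=2n+1$. We denote its balls by $D_r(w)$, and its sub-Laplacian by $\Delta=\partial_{y_1}^2+\sum_{j\geq2}(X_j^2+Y_j^2)$. Fix $a=a(n)>0$ such that $\Q=(-a,a)\times D_a(0)\Subset B_1(0)$.

\begin{lemma}\label{lem:iso}
If $G\subseteq\hh^n$ is bounded and has finite perimeter, then $|G|\leq C\|X_11_G\|^{1/Q}\,\|\nabla^\perp1_G\|$.
\end{lemma}

\begin{proof}
Let $u\geq0$ be smooth with compact support. On the slice at height $s$, the shear $\tau\mapsto\tau+2sy_1$ preserves measure and transforms $\nabla^\perp$ into the horizontal gradient of $\ww$. H\"older's inequality and the Sobolev inequality of $\ww$ (cf. \cite{GN}) give
\[
\int_\ww u^{1+1/Q}dw\leq\Big(\int_\ww u\,dw\Big)^{1/Q}\Big(\int_\ww u^{Q/(Q-1)}dw\Big)^{(Q-1)/Q}\leq C\|X_1u\|_{L^1(\hh^n)}^{1/Q}\int_\ww|\nabla^\perp u|\,dw.
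\]
Integrate in $s$ and apply the result to the left group mollifications of $1_G$. These commute with left-invariant derivatives, so the claim follows in the limit.
\end{proof}

\subsection{Comparison with smooth graphs}
Let $E$ be a perimeter minimizer in $B_1(0)$ which is $\eps$-flat there in the direction $X_1$. In this subsection all sets are intersected with $\Q$. Let $U\Subset D_a(0)$ be open, and let $\varphi$ be smooth near $\overline U$. For $c\geq0$ put
\[
F(s,w)=s-\varphi(w),\qquad G_c=E\cap\{w\in U,\ F>c\}.
\]
Let $\bc$ be the restriction of $|\partial E|$ to $\{w\in U,\ F>c\}$. Let $\gc$ be the measure on the graph $\{F=c\}$ which corresponds to $1_E(\varphi(w)+c,w)\,dw$ on $U$.

\begin{lemma}\label{lem:comp}
If $G_0\Subset(-a,a)\times U$, then for almost every $c>0$
\[
\nabla^\hor1_{G_c}=-\nu_E\,\bc+\nabla^\hor F\,\gc,\qquad\|\bc\|\leq\int|\nabla^\hor F|\,d\gc,\qquad\|\gc\|=-\frac d{dc}|G_c|.
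\]
\end{lemma}

\begin{proof}
Since $\partial_sF=1$, Fubini's theorem gives $|G_c|=\int_c^\infty\|\mathfrak g_{\tilde c}\|\,d\tilde c$. Choose a Lebesgue point $c$ of the map $c\mapsto1_E(\varphi+c,\cdot)\in L^1(U)$ such that $|\partial E|(\{F=c\})=0$. Apply the Leibniz rule to $\chi(F)1_E$, and let $\chi$ converge to the characteristic function of $(c,\infty)$. This gives the first identity. It also shows that removing $G_c$ from $E$ changes the perimeter by $\int|\nabla^\hor F|\,d\gc-\|\bc\|$. By minimality, this quantity is non-negative.
\end{proof}

Write $\nu_E=(\nu_1,\nu^\perp)$ according to $\nabla^\hor=(X_1,\nabla^\perp)$, and put $u(\hat s,w)=1_E(\eps\hat s,w)$.

\begin{proposition}\label{prop:height}
Let $D_{2r}(w_0)\Subset D_a(0)$ and $2\eps\leq r$, and put $\mathcal R=(-a,a)\times D_r(w_0)$. Then
\begin{equation}\label{tilt}
|\partial E|(\mathcal R)\leq Cr^Q,\qquad\int_{\mathcal R}(1-\nu_1)\,d|\partial E|\leq C\eps^2r^{Q-2},\qquad\int_{\mathcal R}|\nu^\perp|\,d|\partial E|\leq C\eps r^{Q-1}.
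\end{equation}
Moreover, for every $\kappa\in[-1,1]$, we have $u(\hat s,w)=0$ for almost every $(\hat s,w)$ with $w\in D_r(w_0)$ and
\begin{equation}\label{height}
\hat s>\kappa+C\Big(r^{-Q}\int_\kappa^1\int_{D_{2r}(w_0)}u\Big)^{\frac1{Q+1}}.
\end{equation}
\end{proposition}

\begin{proof}
Let $U=D_{2r}(w_0)$. By translating and dilating a fixed function on $\ww$, choose a smooth $\phi$ with $0\leq\phi\leq1$, $\phi=0$ on $D_r(w_0)$ and $\phi=1$ near $\partial U$, such that $|\nabla^\perp\phi|\leq C/r$ when $|s|\leq r$. For $\kappa\in[-2,1]$ put $\varphi=\eps(\kappa+4\phi)$. Then $G_0\Subset(-a,a)\times U$. On the support of $\gc$ we have $|s|\leq2\eps$, and so $|\nabla^\perp F|\leq\delta:=C\eps/r$.

The measure $X_11_{G_c}$ has integral zero, and $X_1F=1$. Hence Lemma \ref{lem:comp} gives
\[
\int\nu_1\,d\bc=\|\gc\|,\qquad\|\bc\|\leq\sqrt{1+\delta^2}\,\|\gc\|.
\]
Using $|\nu^\perp|^2\leq2(1-\nu_1)$ and the Cauchy--Schwarz inequality, we deduce that
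\begin{equation}\label{cacc}
\|\bc\|\leq C\|\gc\|,\qquad\int(1-\nu_1)\,d\bc\leq\delta^2\|\gc\|,\qquad\int|\nu^\perp|\,d\bc\leq C\delta\|\gc\|.
\end{equation}
If $\kappa=-2$ and $c<\eps$, then $\partial E\cap\mathcal R\subseteq\{F>c\}$. Since $\|\gc\|\leq Cr^Q$, this proves \eqref{tilt}.

Let now $\kappa\in[-1,1]$. By \eqref{cacc}, $\|X_11_{G_c}\|\leq C\|\gc\|$ and $\|\nabla^\perp1_{G_c}\|\leq C\delta\|\gc\|$. By Lemma \ref{lem:iso}, the absolutely continuous function $V(c)=|G_c|$ satisfies
\[
V\leq C\delta\Big(-\frac{dV}{dc}\Big)^{1+1/Q}
\]
almost everywhere. So, as long as it is positive, $V^{1/(Q+1)}$ decreases at a rate at least $C^{-1}\delta^{-Q/(Q+1)}$. Therefore $V(c)=0$ for $c\geq C\delta^{Q/(Q+1)}V(0)^{1/(Q+1)}$. Since $V(0)\leq\eps\int_\kappa^1\int_Uu$ and $\varphi=\eps\kappa$ on $D_r(w_0)$, the second claim follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:impr}}
By a rotation we may assume $\nu=X_1$. The constants $\varrho$ and $C_0$ will be fixed in Step 4, in terms of $n$ only. If no $\eps_0$ works, there are minimizers $E_j$ with $0\in\partial E_j$, which are $\eps_j$-flat with $\eps_j\to0$, and for which the conclusion fails. Put $u_j(\hat s,w)=1_{E_j}(\eps_j\hat s,w)$ and $D=D_{a/4}(0)$.

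\emph{Step 1: compactness.} By \eqref{tilt}, the measures
\[
\partial_{\hat s}u_j,\qquad(\partial_{y_1}-2\eps_j\hat s\,\partial_\tau)u_j,\qquad X_lu_j,\qquad Y_lu_j\qquad(l\geq2)
\]
have uniformly bounded mass in $(-2,2)\times D$. The positive part of $\partial_{\hat s}u_j$ has mass $O(\eps_j^2)$.

Since $[X_2,Y_2]=-2\partial_\tau$, a translation by $h$ in $\tau$ is a composition of four measure-preserving flows of $\pm X_2,\pm Y_2$, each for a time of order $\sqrt{|h|}$. Hence mollifying $u_j$ in $\tau$ at scale $h$ changes it by $O(\sqrt h)$ in $L^1_{\rm loc}$, uniformly in $j$. For fixed $h$, the mollified functions are locally bounded in the Euclidean space $BV$, because $\partial_\tau$ commutes with the above fields. So a subsequence of $(u_j)$ converges in $L^1((-2,2)\times D)$. The limit is a characteristic function which is non-increasing in $\hat s$. It is therefore that of a subgraph $\{\hat s<\psi(w)\}$, with $|\psi|\leq1$.

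\emph{Step 2: upper and lower limits.} For $w\in D$, let $\psi^*(w)$ be the infimum of the numbers $\kappa$ with the following property: for some neighbourhood $U$ of $w$ and all large $j$, $u_j=0$ almost everywhere on $\{\hat s>\kappa\}\cap(\rr\times U)$. Define $\psi_*$ symmetrically, with $u_j=1$ on $\{\hat s<\kappa\}$. Then $\psi^*$ is upper semicontinuous, $\psi_*$ is lower semicontinuous, and $-1\leq\psi_*\leq\psi^*\leq1$. Also $\psi_*\leq\psi\leq\psi^*$ almost everywhere.

Let $w_0$ be a Lebesgue point of $\psi$ with respect to the balls of $\ww$. Use \eqref{height} with $\kappa=\psi(w_0)$ and let $j\to\infty$. For small $r$ we get
\[
\psi^*(w_0)\leq\psi(w_0)+C\Big(r^{-Q}\int_{D_{2r}(w_0)}|\psi-\psi(w_0)|\Big)^{\frac1{Q+1}}.
\]
Letting $r\to0$, we find that $\psi^*=\psi$ almost everywhere. The complement of $E_j$, rotated by $z\mapsto-z$, is again an $\eps_j$-flat minimizer. So also $\psi_*=\psi$ almost everywhere.

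\emph{Step 3: the limit is harmonic.} Let $U\Subset D$ be open. Let $\varphi$ be smooth near $\overline U$, with $\Delta\varphi<0$ on $\overline U$ and $\psi^*<\varphi$ on $\partial U$. We claim that $\psi^*\leq\varphi$ in $U$.

For large $j$, Lemma \ref{lem:comp} applies to $E_j$ and $F=s-\eps_j\varphi$, by the definition of $\psi^*$ and the compactness of $\partial U$. On $G_0$ we have $s=O(\eps_j)$. Hence the unit field $Z=\nabla^\hor F/|\nabla^\hor F|$ satisfies
\[
\divv Z=-\eps_j\Delta\varphi+O(\eps_j^2)>0\qquad\text{on }G_0.
\]
On the other hand, by Lemma \ref{lem:comp}, for almost every $c>0$
\[
\int_{G_c}\divv Z=\int\langle Z,\nu_{E_j}\rangle\,d\bc-\int|\nabla^\hor F|\,d\gc\leq0.
\]
So $|G_0|=0$ for large $j$, and the claim follows.

Now let $H\in C(\overline U)$ be $\Delta$-harmonic in $U$, with $\psi^*\leq H$ on $\partial U$. Apply the claim to $H+\delta(1+a^2-y_1^2)$ on slightly smaller open sets, and let $\delta\to0$. This gives $\psi^*\leq H$ in $U$. Thus $\psi^*$ is $\Delta$-subharmonic. In the same way, $\psi_*$ is $\Delta$-superharmonic.

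We use two facts from the potential theory of sub-Laplacians (cf. \cite[Chapters 5, 7 and 8]{BLU}). First, subharmonic functions satisfy $f(w)\leq M_rf(w)$ for small $r$, where the solid mean value operator $M_r$ is integration against a probability density supported near $w$. Second, a continuous function which is both subharmonic and superharmonic is smooth and harmonic. By Step 2, at every point of $D$ and for small $r$,
\[
\psi^*\leq M_r\psi^*=M_r\psi_*\leq\psi_*.
\]
So $\psi^*=\psi_*$ everywhere, and this function, still denoted by $\psi$, is smooth and harmonic.

\emph{Step 4: conclusion.} By the definition of $\psi^*$ and $\psi_*$, for every $\delta>0$ and all large $j$,
\begin{equation}\label{uniform}
\{s<\eps_j(\psi-\delta)\}\subseteq E_j\subseteq\{s<\eps_j(\psi+\delta)\}\qquad\text{in }(-a,a)\times D_{a/8}(0).
\end{equation}
Since $0\in\partial E_j$, it follows that $\psi(0)=0$. As $|\psi|\leq1$, interior estimates and Taylor's formula provide a linear function $L$ of $(y_1,z_2,\dots,z_n)$, with coefficients bounded by $C$, such that $|\psi-L|\leq Cr^2$ on $D_r(0)$ for $r\leq a/8$.

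Moreover, $B_\varrho(0)\subseteq(-\varrho,\varrho)\times D_{C\varrho}(0)$. So we can fix $\varrho=\varrho(n)$ such that $B_\varrho(0)\subseteq(-a,a)\times D_{a/8}(0)$ and $|\psi-L|\leq\varrho/4$ on $B_\varrho(0)$. Take $\delta=\varrho/4$ in \eqref{uniform}. Then, inside $B_\varrho(0)$,
\[
\{x_1-\eps_jL<-\eps_j\varrho/2\}\subseteq E_j\subseteq\{x_1-\eps_jL<\eps_j\varrho/2\}.
\]
The linear function $x_1-\eps_jL$ of $z$ has gradient of norm at least one. The direction $\tilde\nu$ of this gradient satisfies $|\tilde\nu-X_1|\leq C_0\eps_j$ for a suitable $C_0=C_0(n)$. Hence $E_j$ is $\frac{\eps_j}2$-flat in $B_\varrho(0)$ in the direction $\tilde\nu$, a contradiction. \qed

\section{The Bernstein problem for perimeter minimizers}\label{sec:bern}

\begin{proof}[Proof of Theorem \ref{thm:flat}]
Put $\eps_1=\eps_0/4$. Neither $E$ nor its complement is null, so we can fix $p\in\partial E$. For large $j$, $E$ is $\eps_0$-flat in $B_{R_j/2}(p)$. Iterating Theorem \ref{thm:impr}, we see that $E$ is $2^{-l}\eps_0$-flat in the ball with centre $p$ and radius $\varrho^lR_j/2$, for every $l\geq0$.

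Given $r>0$, let $l_j$ be the largest $l$ for which this radius is at least $r$. Then $l_j\to\infty$, and $E$ is $2^{-l_j}\eps_0\varrho^{-1}$-flat in $B_r(p)$. Along a subsequence the corresponding directions converge. So $E$ agrees in $B_r(p)$ with a vertical half-space whose boundary contains $p$. As $r$ is arbitrary, $E$ is a vertical half-space.

Finally, suppose that the dilates of $E$ by factors $1/R_j\to0$ converge in $L^1_{\rm loc}$ to a vertical half-space with the origin on its boundary. By \eqref{density}, they are $\eps_1$-flat in $B_1(0)$ for large $j$, and the first part applies. If the boundary of the limit misses the origin, then the limit is null or full near the origin. In view of \eqref{density} at a point of $\partial E$, this cannot happen.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:reg}]
At a point $p_0$ of the reduced boundary, the blow-up of $E$ is the vertical half-space with outer normal $\nu_E(p_0)$ (cf. \cite{FSSC}). By \eqref{density}, there is $R>0$ such that $E$ is $\eps_0$-flat in $B_R(p)$ for all $p\in\partial E$ close to $p_0$.

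Iterate Theorem \ref{thm:impr} at each such $p$. The directions converge geometrically to a unit vector $\nu(p)$. For $r\leq R$, the set $E$ is $C(r/R)^\gamma$-flat in $B_r(p)$ in the direction $\nu(p)$, where $\varrho^\gamma=\frac12$. If $p,\tilde p$ are at a small distance $r$, comparing the flatness in $B_{2r}(p)$ with that in $B_r(\tilde p)$ gives $|\nu(p)-\nu(\tilde p)|\leq C(r/R)^\gamma$.

By the blow-up theorem again, $\nu=\nu_E$ on the reduced boundary near $p_0$. A set of finite perimeter whose normal is the restriction of a continuous map has an $\hh$-regular boundary, by a theorem of Monti and Vittone \cite{MV1}. This concludes the proof.
\end{proof}

\begin{remark}\label{rem:H1}
The assumption $n\geq2$ cannot be removed from Theorem \ref{thm:flat}. In $\hh^1$ and for $c>0$, consider the non-flat cone $\{t>xy+cx|x|\}$, of the type found in \cite{MSV}. It is calibrated by the divergence-free field $(cX_1+\operatorname{sgn}(x)Y_1)/\sqrt{1+c^2}$, so it is a global perimeter minimizer. It is also $O(c^{-1/2})$-flat in every ball centred at the origin.
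\end{remark}

\end{document}
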